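# Brouwer Fixed Points of Random Networks with Arbitrary Local Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a network of $n$ units with bounded states of fixed dimension, each of which applies its own Lipschitz map to weighted sums of the states. Brouwer's theorem guarantees a fixed point, but for worst-case weights even a constant-accuracy approximation is PPAD-hard. We show that the problem is easy when the weight matrices have independent sub-Gaussian entries. For every fixed $\varepsilon>0$, a point that satisfies every equation to within $\varepsilon$ can be found with high probability in $O(n^2)$ operations, which is linear in the size of the input. The local maps may differ across units and may use a matrix together with its transpose. No contraction, monotonicity or potential is assumed. The result covers chaotic recurrent neural networks at every gain and every degree of reciprocity.

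**Keywords:** Approximate Message Passing, Average-Case Complexity, Brouwer Fixed Point, Random Recurrent Networks, Stochastic Control

## 1 Introduction

Many high-dimensional equilibria solve equations of the form $x_i=\varphi_i\big(\sum_jG_{ij}x_j\big)$, $i=1,\dots,n$. Examples are the rest states of recurrent neural networks (Sompolinsky, Crisanti and Sommers, 1988), the outputs of deep equilibrium models (Bai, Kolter and Koltun, 2019), and choice probabilities under social interactions (Brock and Durlauf, 2001). Bounded continuous responses always admit a solution. Finding one is a different matter.

Efficient methods are known under structural restrictions: a contraction, a monotone operator (Winston and Kolter, 2020), or an energy function (Hopfield, 1984). With no restriction, the equations express generalized circuits, whose solutions are PPAD-hard to approximate within a fixed constant (Rubinstein, 2018). The standard model between these extremes takes $G$ to be a dense random matrix. Beyond a critical coupling strength its dynamics become chaotic, and Kac–Rice calculations predict exponentially many unstable fixed points (Wainrib and Touboul, 2013; Stubenrauch et al., 2023). To our knowledge, the literature has left open whether an approximate fixed point can be found efficiently in this phase, even for the scalar $\tanh$ network with external inputs.

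We answer this question affirmatively for all bounded Lipschitz responses, with states of any fixed dimension. Only the weights are random. The responses may be chosen by an adversary who does not see the weights.

The method builds the state from many small random steps. Through the curvature of the responses, these steps produce a systematic second-order displacement at each unit. In a large network this displacement is predictable, so the units can plan for it. Two facts make the plan work. The first is topological. A martingale that may move, at each step, along any plane of half the ambient dimension can be steered onto the graph of any bounded Lipschitz map. The second uses that there are as many equations as unknowns. A trace identity shows that the network can realize these steps with an error whose variance is an arbitrarily small multiple of the variance of the steps. Since the state is bounded, the total error is small.

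We obtain two main results. Theorem 1 shows that the infinite-network limit of the fixed point map always has approximate fixed points. Theorem 2 converts this into a linear-time algorithm with a guarantee at every unit. As in the hardness results, accuracy refers to the residual of the equations and not to the distance from an exact solution. The constant in the running time depends on the accuracy and on the Lipschitz constant, and we do not estimate it.

### 1.1 Related literature

The first related strand concerns equilibria of random networks. In the chaotic phase they have been located by numerical minimization without guarantees (Sussillo and Barak, 2013; Stubenrauch et al., 2023; Takeuchi, Takahashi and Kabashima, 2026). Rigorous constructions by approximate message passing (AMP) apply in stable regimes (Bolthausen, 2014; Akjouj et al., 2023; Gueddari, Hachem and Najim, 2024). For general Brouwer maps, the smoothed bounds of Attias et al. (2025) remain exponential in the dimension. Our result needs no stability condition.

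The second strand is incremental optimization of random functions (Subag, 2021; Montanari, 2019), whose martingale design we adopt. Montanari and Zhou (2024) and Huang, Sellke and Sun (2026) describe the reach of such algorithms in projection pursuit by stochastic control problems. The latter reveal the disorder along a Brownian bridge, and we use the same device on a single vector. The closest work on equation solving is that of Montanari and Subag (2023, 2024, 2026), on rotationally invariant polynomial systems on a sphere. For some of those systems, solutions exist but Lipschitz algorithms cannot approximate them. For network fixed points we find that no algorithmic threshold occurs.

Several other ingredients have precedents. Gaussian steps inside a constraint subspace appear in Lovett and Meka (2015). Martingales with projection-valued volatility represent mean curvature flow in arbitrary codimension (Ambrosio and Soner, 1996; Soner and Touzi, 2003), although our steering lemma is proved directly. Our consistency equations are of matrix Dyson type (Helton, Rashidi Far and Speicher, 2007). The limit space is related to the constructions of Voiculescu (1991) and Jones and Pesenti (2025), and the final repair resembles the multi-scale corrections of Kim and Roche (1998).

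Section 2 introduces the model and the algorithm, and Section 3 states the results. Section 4 gives applications and Section 5 concludes. All proofs are in Appendices A and B.

## 2 Random Network Models

Write $[n]=\{1,\dots,n\}$. Unit $i\in[n]$ has a state $x_i\in\mathbb R^k$, which is the $i$th row of $x\in\mathbb R^{n\times k}$. The units interact through $n\times n$ matrices $G_1,\dots,G_p$. Put $M_s=G_s$ and $M_{p+s}=G_s^\top$ for $s\in[p]$. For $s\in[2p]$, let $\bar s=s\pm p$ be the index of the transpose of $M_s$. Put also $M_{\rm id}=I_n$ and $M_{\rm av}=n^{-1}\mathbf 1\mathbf 1^\top$. The inputs of the units are the rows of
$$Tx=(M_{\rm id}x,\ M_{\rm av}x,\ M_1x,\dots,M_{2p}x)\in\mathbb R^{n\times r},\qquad r=(2p+2)k.$$
Thus a unit sees its own state, the average state, and all the weighted sums. We write $Tx=(x,T^\circ x)$.

Given response maps $\varphi_i:\mathbb R^r\to[-1,1]^k$, define $\Phi(x)_i=\varphi_i((Tx)_i)$. An *$\varepsilon$-fixed point* is an $x\in[-1,1]^{n\times k}$ such that
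$$\max_{i\in[n]}|x_i-\Phi(x)_i|\le\varepsilon,$$
where $|\cdot|$ is the Euclidean norm. We charge unit cost for a real arithmetic operation, a comparison, a standard normal draw, and an evaluation of one $\varphi_i$.

### 2.1 Classification and Message Passing

A *program* starts from finitely many independent $N(0,I_n)$ vectors $\gamma_0,\gamma_1,\dots$, called seeds, and executes a finite list of instructions that does not depend on $n$. Each instruction either multiplies an earlier vector by some $M_s$, $s\in[2p]$, or applies a fixed polynomial coordinatewise to earlier vectors. Running a program costs $O(n^2)$.

The algorithm uses a finite set of types of response maps, a finite set $\mathcal M$ of distributions over the types, and one program for each $\mu\in\mathcal M$. It also uses step functions $f_\mu$ that map a standard normal variable to a type with law $\mu$. These objects are fixed in advance and do not depend on $n$ or on the instance. They are specified in Appendix A.4.

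> **Algorithm 1: Approximate Fixed Point**
>
> 1. *Classification.* Evaluate each $\varphi_i$ on a fixed finite grid and record its type $t_i$. Choose $\mu\in\mathcal M$ closest to the type frequencies.
> 2. *Message passing.* Draw the seeds. Reorder the entries of $\gamma_0$ so that $f_\mu(\gamma_{0i})=t_i$ for as many $i$ as possible. Run the program for $\mu$ to obtain $y\in\mathbb R^{n\times k}$.
> 3. *Repair.* Apply Algorithm 2 to $x=\Phi(y)$.

### 2.2 Local Repair

The second step leaves a residual that is small on average. The following procedure corrects the exceptional units. Its grid is a fixed finite subset of $[-1,1]^k$.

> **Algorithm 2: Repair**
>
> 1. Set $z=T^\circ x$, $t=0$, and $\mathcal S_0=\{i:|x_i-\varphi_i(x_i,z_i)|>\varepsilon/2\}$.
> 2. If $\mathcal S_t$ is empty, output $x$.
> 3. For each $i\in\mathcal S_t$, replace $x_i$ by a grid point $c$ with $|c-\varphi_i(c,z_i)|\le\varepsilon/2$.
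> 4. Update $z=T^\circ x$. Let $\mathcal S_{t+1}$ be the set of units whose $z_i$ has just moved by more than $2^{-t-2}\varepsilon/L$, where $L$ is the Lipschitz constant of the responses.
> 5. If $|\mathcal S_{t+1}|>|\mathcal S_t|/8$, report failure. Otherwise increase $t$ by one and return to line 2.

## 3 Large Network Theory

We let $n\to\infty$ with $k$, $p$, $L\ge1$ and $\varepsilon>0$ fixed.

**Assumption 1.**

(i) *The entries of $\sqrt n\,G_1,\dots,\sqrt n\,G_p$ are i.i.d. from a fixed sub-Gaussian law with mean zero and variance one.*

(ii) *The maps $\varphi_1,\dots,\varphi_n$ are non-random and belong to the class $\mathcal L$ of $L$-Lipschitz maps from $\mathbb R^r$ to $[-1,1]^k$.*

Under (i) the random inputs are of order one, so the disorder does not average out. Correlated and symmetric weights are covered, because a response may combine the inputs from several matrices and their transposes. In (ii) the maps may change with $n$, and $L$ may be arbitrarily large.

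### 3.1 The Limit Space

We first define random variables that describe a typical coordinate of the vectors in a program. Let $\mathcal F_0$ be generated by independent standard normal scalars, again denoted $\gamma_0,\gamma_1,\dots$. Write $\mathcal H_t=L^2(\mathcal F_t)$ and $\mathcal H_{-1}=\{0\}$. Given $\mathcal F_t$, take isonormal Gaussian processes $\ell_1,\dots,\ell_{2p}$ on $\mathcal H_t\ominus\mathcal H_{t-1}$, independent of each other and of $\mathcal F_t$. Adjoin them to $\mathcal F_t$ to obtain $\mathcal F_{t+1}$.

Let $\mathcal H=L^2(\bigvee_t\mathcal F_t)$, with norm $\|\cdot\|$. Each $\ell_s$ extends to a linear isometry of $\mathcal H$ into itself. The variables $\ell_sU$, for $s\in[2p]$ and $U\in\mathcal H$, are jointly Gaussian, centered and independent of $\mathcal F_0$. They satisfy
$$\mathbb E[(\ell_sU)(\ell_{s'}V)]=1\{s=s'\}\,\mathbb E[UV].\tag{1}$$
Define operators of norm at most two by
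$$\mathsf M_s=\ell_s+\ell_{\bar s}^{*},\qquad \mathsf M_{\rm id}U=U,\qquad \mathsf M_{\rm av}U=\mathbb EU.$$
Build $\mathsf T:\mathcal H^k\to\mathcal H^r$ from these operators as $T$ is built from the matrices. The *limit* of a program is obtained by executing its instructions in $\mathcal H$, with $\mathsf M_s$ in place of $M_s$.

**Proposition 1.** *Suppose Assumption 1(i) holds.*

(a) *For any program, the joint empirical law of the coordinates of its vectors converges in probability, in the 2-Wasserstein distance, to the joint law of their limits.*

(b) *The limits of program vectors are dense in $\mathcal H$.*

Part (a) restates a known state evolution theorem. By part (b), we may design a solution freely in $\mathcal H$ and approximate it by a program afterwards.

### 3.2 Approximate Fixed Points in the Limit

**Theorem 1.** *Let $\varphi^1,\dots,\varphi^q\in\mathcal L$, and let $\tau$ be a measurable function of $\gamma_0$ with values in $[q]$. Then*
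$$\inf_{X\in\mathcal H^k}\big\|X-\varphi^\tau(\mathsf TX)\big\|=0.$$

This is the central step. It does not follow from general fixed point theory, because every bounded convex set that is not totally bounded has a Lipschitz self-map without approximate fixed points (Lin and Sternfeld, 1985). Nor does it follow from Brouwer's theorem at finite $n$, since those fixed points need not be close to the output of any program.

### 3.3 From Average to Uniform Accuracy

**Proposition 2.** *Under Assumption 1 there are $\varepsilon_0>0$ and events $\mathcal E_n$, not depending on the response maps, with $\Pr(\mathcal E_n)\to1$ and the following property. On $\mathcal E_n$, Algorithm 2 turns every $x\in[-1,1]^{n\times k}$ with $\|x-\Phi(x)\|_F\le\varepsilon_0\sqrt n$ into an $\varepsilon$-fixed point. Its cost is always $O(n^2)$.*

Here $\|\cdot\|_F$ is the Frobenius norm. The statement holds for all starting points simultaneously, so $x$ may depend on the matrices.

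### 3.4 Guarantee for the Algorithm

**Theorem 2.** *Fix $k$, $p$, $L$, $\varepsilon$ and the law in Assumption 1(i). The types and programs in Algorithm 1 can be chosen so that*

(a) *the algorithm uses $O(n^2)$ operations, of which $O(n)$ are evaluations of response maps;*

(b) $\displaystyle\inf_{\varphi_1,\dots,\varphi_n\in\mathcal L}\Pr(\text{the output is an }\varepsilon\text{-fixed point})\to1.$

The randomness of the weights cannot be dropped unless PPAD is tractable. If $G_1$ and $G_2$ instead select the two inputs of each gate of a generalized circuit, the gates can be written as Lipschitz responses, and the problem is PPAD-hard for fixed $L$ and $\varepsilon$ (Rubinstein, 2018). Theorem 2 shows that no choice of gates preserves this hardness under dense random wiring.

## 4 Applications to Recurrent Networks

The rate network with gain $g$ and inputs $h_i$ follows $\dot x_i=-x_i+\tanh(g(Jx)_i+h_i)$. Take $J=aG_1+bG_1^\top$ with $a^2+b^2=1$. The correlation $2ab$ between $J_{ij}$ and $J_{ji}$ then ranges over $[-1,1]$. The responses are $g$-Lipschitz whatever the inputs, so Theorem 2 applies.

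**Corollary 1.** *Fix $g>0$, $a$, $b$ and $\varepsilon>0$. For any non-random $h\in\mathbb R^n$, a state with $\max_i|\dot x_i|\le\varepsilon$ can be found in $O(n^2)$ operations with probability tending to one.*

Vector states cover further architectures. The equilibrium equations of a gated network are
$$x^{(1)}_i=\tanh\big(g(G_1x^{(2)})_i+h_i\big),\qquad x_i^{(2)}=\frac{\tanh\big(g(G_1x^{(2)})_i+h_i\big)}{1+\exp\big(-\tilde g(G_2x^{(1)})_i-\tilde h_i\big)},$$
which is the case $k=p=2$. An equilibrium model with a fixed number of layers and bounded Lipschitz activations is handled with one coordinate per layer, and its layers may share or transpose their weights. A deterministic component $n^{-1}uv^\top$ with bounded $u_i,v_i$ is handled by adding $v_ix_i$, suitably rescaled, as a coordinate and reading its average.

## 5 Conclusion

Approximate Brouwer fixed points of dense random networks can be computed in linear time for arbitrary bounded Lipschitz responses. The transition to chaos is therefore not a computational transition for this problem. Our argument does not reach exact fixed points or networks of bounded degree.

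## References

Akjouj, I., W. Hachem, M. Maïda and J. Najim (2023). Equilibria of large random Lotka–Volterra systems with vanishing species: a mathematical approach. arXiv:2302.07820.

Ambrosio, L. and H. M. Soner (1996). Level set approach to mean curvature flow in arbitrary codimension. *J. Differential Geom.* 43.

Attias, I., Y. Dagan, C. Daskalakis, R. Yao and M. Zampetakis (2025). Smoothed analysis of Nash equilibrium and fixed point computation, and efficiency of the homotopy method. arXiv:2501.10884.

Bai, S., J. Z. Kolter and V. Koltun (2019). Deep equilibrium models. *NeurIPS*.

Bolthausen, E. (2014). An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model. *Comm. Math. Phys.* 325.

Brock, W. and S. Durlauf (2001). Discrete choice with social interactions. *Rev. Econ. Stud.* 68.

Golikov, E. and G. Yang (2022). Non-Gaussian tensor programs. *NeurIPS*.

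Gueddari, M.-Y., W. Hachem and J. Najim (2024). Elliptic approximate message passing and an application to theoretical ecology. arXiv:2402.08271.

Helton, J. W., R. Rashidi Far and R. Speicher (2007). Operator-valued semicircular elements. *Int. Math. Res. Not.*

Hopfield, J. (1984). Neurons with graded response have collective computational properties like those of two-state neurons. *PNAS* 81.

Huang, B., M. Sellke and N. Sun (2026). Algorithmic threshold for high-dimensional projection pursuit I: general theory. arXiv:2608.29416.

Jones, C. and L. Pesenti (2025). Fourier analysis of iterative algorithms. *ICALP*.

Kim, J. H. and J. Roche (1998). Covering cubes by random half cubes, with applications to binary neural networks. *J. Comput. System Sci.* 56.

Lin, P. K. and Y. Sternfeld (1985). Convex sets with the Lipschitz fixed point property are compact. *Proc. Amer. Math. Soc.* 93.

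Lovett, S. and R. Meka (2015). Constructive discrepancy minimization by walking on the edges. *SIAM J. Comput.* 44.

Montanari, A. (2019). Optimization of the Sherrington–Kirkpatrick Hamiltonian. *FOCS*.

Montanari, A. and E. Subag (2023). Solving systems of random equations via first and second-order optimization algorithms. arXiv:2306.13326.

Montanari, A. and E. Subag (2024). On Smale's 17th problem over the reals. Preprint.

Montanari, A. and E. Subag (2026). Tight Lipschitz hardness for solving random polynomial equations. arXiv:2611.28390.

Montanari, A. and K. Zhou (2024). Which exceptional low-dimensional projections of a Gaussian point cloud can be found in polynomial time? Preprint.

Rubinstein, A. (2018). Inapproximability of Nash equilibrium. *SIAM J. Comput.* 47.

Sompolinsky, H., A. Crisanti and H. J. Sommers (1988). Chaos in random neural networks. *Phys. Rev. Lett.* 61.

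Soner, H. M. and N. Touzi (2003). A stochastic representation for mean curvature type geometric flows. *Ann. Probab.* 31.

Stubenrauch, J., C. Keup, A. Kurth, M. Helias and A. van Meegen (2023). The distribution of unstable fixed points in chaotic neural networks. arXiv:2210.07877.

Subag, E. (2021). Following the ground states of full-RSB spherical spin glasses. *Comm. Pure Appl. Math.* 74.

Sussillo, D. and O. Barak (2013). Opening the black box. *Neural Comput.* 25.

Takeuchi, S., T. Takahashi and Y. Kabashima (2026). Counting fixed points in partially symmetric randomly coupled dynamics: a replica approach. arXiv:2612.36818.

Vershynin, R. (2018). *High-Dimensional Probability.* Cambridge University Press.

Voiculescu, D. (1991). Limit laws for random matrices and free products. *Invent. Math.* 104.

Wainrib, G. and J. Touboul (2013). Topological and dynamical complexity of random neural networks. *Phys. Rev. Lett.* 110.

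Winston, E. and J. Z. Kolter (2020). Monotone operator equilibrium networks. *NeurIPS*.

Yang, G. (2020). Tensor programs III: neural matrix laws. arXiv:2009.10685.

# Appendices

Appendix A proves the results of Section 3 with the help of two lemmas, which are proved in Appendix B. The letter $C$ denotes a constant that may change from line to line. For a matrix, $\|\cdot\|$ is the operator norm, and for a random vector it is the $L^2$ norm. The entrywise product of matrices is written $\circ$. The two halves of $w\in\mathbb R^{2r}$ are $[w]_1$ and $[w]_2$, and the $r\times r$ blocks of a $2r\times2r$ matrix $\Pi$ are $\Pi^{11},\Pi^{12},\Pi^{21},\Pi^{22}$.

## A Proofs of Main Results

### A.1 Proof of Proposition 1

We use the master theorem of Yang (2020, Theorem 2.10), extended to non-Gaussian entries by Golikov and Yang (2022, Theorem 3.7). For our programs it reads as follows. Attach a random variable $Z^x$ to each program vector $x$. Seeds receive independent standard normal variables, and a polynomial instruction applies the same polynomial to the attached variables. A product receives
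$$Z^{M_sx}=\widehat Z^{M_sx}+\sum_yZ^y\,\mathbb E\Big[\frac{\partial Z^x}{\partial\widehat Z^{M_{\bar s}y}}\Big],\tag{A.1}$$
where the sum is over earlier products $M_{\bar s}y$. The variables $\widehat Z$ are centered, jointly Gaussian and independent of the seeds, with $\mathbb E\widehat Z^{M_sx}\widehat Z^{M_{s'}y}=1\{s=s'\}\mathbb EZ^xZ^y$. Then, under Assumption 1(i),
$$\frac1n\sum_{i\in[n]}f(x^1_i,\dots,x^d_i)\to\mathbb Ef(Z^{x^1},\dots,Z^{x^d})$$
in probability, for every smooth $f$ that is polynomially bounded together with each of its derivatives.

Part (a). If $U$ is a polynomial in the seeds and in $\ell_{s_1}U_1,\dots,\ell_{s_d}U_d$, Gaussian integration by parts and (1) give
$$\ell_s^*U=\sum_{j:\,s_j=s}U_j\,\mathbb E\Big[\frac{\partial U}{\partial(\ell_{s_j}U_j)}\Big].\tag{A.2}$$
By induction along the program we may therefore take $\widehat Z^{M_sx}=\ell_sZ^x$, and (A.1) becomes $Z^{M_sx}=\mathsf M_sZ^x$. So $Z^x$ is the limit of $x$. The master theorem gives weak convergence and convergence of second moments, which together prove (a).

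Part (b). The limits form an algebra $\mathcal D$ that is invariant under each $\mathsf M_s$. Let $\mathcal P_0$ be the polynomials in the seeds. Let $\mathcal P_{t+1}$ be the polynomials in the seeds and in the $\ell_sU$ with $U\in\mathcal P_t$. These spaces increase with $t$. Polynomials in a Gaussian family are dense in the $L^2$ space it generates, so $\mathcal P_t$ is dense in $\mathcal H_t$ by induction.

Clearly $\mathcal P_0\subset\mathcal D$. Suppose $\mathcal P_t\subset\mathcal D$ and let $U\in\mathcal P_t$. By (A.2), $\ell_{\bar s}^*U\in\mathcal P_t$. Hence $\ell_sU=\mathsf M_sU-\ell_{\bar s}^*U\in\mathcal D$, and so $\mathcal P_{t+1}\subset\mathcal D$. ∎

### A.2 Proof of Theorem 1

Let $\mathbb G$ be the set of orthogonal projections of rank $r$ on $\mathbb R^{2r}$. A *policy* with $K$ steps consists of a point $y_0\in\mathbb R^r$ and Borel maps $P_j:(\mathbb R^{2r})^{j-1}\to\mathbb G$, $j\in[K]$. Given $2r\times2r$ matrices $N_1,\dots,N_K$, an $r\times r$ matrix $\bar\chi$ and a vector $c\in\mathbb R^r$, its *endpoint* is
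$$\binom ZY=\binom{c+\bar\chi y_0}{y_0}+\frac1{\sqrt K}\sum_{j\in[K]}N_jP_j(g_1,\dots,g_{j-1})\,g_j,\tag{A.3}$$
where the $g_j$ are independent $N(0,I_{2r})$ vectors.

**Lemma A.1.** *For all $r$, $\Lambda$ and $\lambda>0$ there is an integer $K$ with the following property. Let $\psi:\mathbb R^r\to[-1,1]^r$ be $\Lambda$-Lipschitz, let $N_1,\dots,N_K$ be invertible, and let $\|N_j\|,\|\bar\chi\|,|c|\le\Lambda$. Then some policy has $\mathbb E|Y-\psi(Z)|^2<\lambda$.*

We will choose the matrices so that $Z$ is close to the input that $Y$ produces in the network.

**Step 1: One operator per coordinate.** Each coordinate $a\in[r]$ of the input has a label $s(a)\in\{{\rm id},{\rm av}\}\cup[2p]$. Define $\mathsf W$ on $\mathcal H^r$ by $(\mathsf WY)_a=\mathsf M_{s(a)}Y_a$, so that $\mathsf TX=\mathsf W(X,\dots,X)$. Let $\psi^t=(\varphi^t,\dots,\varphi^t)$, with $2p+2$ copies. For $Y\in\mathcal H^r$, the vector $X=\varphi^\tau(\mathsf WY)$ satisfies
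$$\|X-\varphi^\tau(\mathsf TX)\|\le2L\|Y-\psi^\tau(\mathsf WY)\|.$$
It suffices to make the right side small.

Let $D_{\rm id}$ and $D_{\rm av}$ be the diagonal matrices that indicate the labels id and av. For labels in $[2p]$ and $U\in\mathcal H^r$, set
$$S_{aa'}=1\{s(a')=s(a)\},\qquad R_{aa'}=1\{s(a')=\overline{s(a)}\},$$
$$\ell(U)_a=\ell_{s(a)}U_a,\qquad\tilde\ell(U)_a=\ell_{\overline{s(a)}}\,U_a.$$
Set these quantities to zero whenever a label is id or av. The matrix $S$ is positive semidefinite. By (1),
$$\mathbb E\,\ell(U)\ell(V)^\top=\mathbb E\,\tilde\ell(U)\tilde\ell(V)^\top=S\circ\mathbb EUV^\top,\qquad\mathbb E\,\ell(U)\tilde\ell(V)^\top=R\circ\mathbb EUV^\top.\tag{A.4}$$

**Step 2: Self-consistent parameters.** Fix $\lambda\in(0,1)$ and put $\rho=\sqrt r+1$. Let $\Theta$ be the compact convex set of tuples $\theta=(b,\Omega,(Q_j,\widehat Q_j,H_j)_{j\in[K]})$, where $b\in\mathbb R^r$, the other entries are $r\times r$ matrices, and
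$$|b|\le\rho,\qquad\Omega\succeq0,\quad\operatorname{tr}\Omega\le\rho^2,\qquad0\preceq Q_j,\widehat Q_j\preceq\lambda^{-1}I,\qquad\|H_j\|\le\lambda^{-1}.$$
For $\theta\in\Theta$ define
$$\Sigma=S\circ\Omega+\lambda I,\quad A_j=S\circ Q_j+\Sigma,\quad B_j=S\circ\widehat Q_j+\lambda I,\quad\chi_j=R\circ H_j+D_{\rm id},$$
$$N_j=\begin{pmatrix}A_j^{1/2}&\chi_jB_j^{-1/2}\\0&B_j^{-1/2}\end{pmatrix},\qquad\bar\chi=\frac1K\sum_j\chi_j,\qquad c=D_{\rm av}b.$$
The Schur product theorem gives $A_j,B_j\succeq\lambda I$. Hence $N_j$ is invertible. Moreover, $\|N_j\|$, $\|\bar\chi\|$, $|c|$ and the Lipschitz constants of the $\psi^t$ are bounded by some $\Lambda(r,L,\lambda)$ that does not depend on $K$. We take $K$ from Lemma A.1 and put $\delta=1/K$.

For each $\theta$, the lemma provides a family of policies, one for each $t\in[q]$, with $\mathbb E|Y-\psi^t(Z)|^2<\lambda$. Each of these policies has $|y_0|=|\mathbb EY|\le\rho$. For a fixed policy the expectation is continuous in $\theta$, so the same family satisfies the strict inequalities on a neighborhood of $\theta$. Cover $\Theta$ by finitely many such neighborhoods, and take a continuous partition of unity $(\alpha_\nu)$ subordinate to this cover.

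Given $\theta$, draw a family $\nu$ with probabilities $\alpha_\nu(\theta)$, independently of $\tau$, and use its policy for type $\tau$. The resulting random policy, whose starting point we call $Y_0$, satisfies
$$\|Y-\psi^\tau(Z)\|^2<\lambda.\tag{A.5}$$
The moments of $Y_0$ and the matrices $\Pi_j=\mathbb EP_j$ are continuous in $\theta$. Also $0\preceq\Pi_j\preceq I$ and $\operatorname{tr}\Pi_j=r$. Consider the equations
$$\begin{gathered}b=\mathbb EY_0,\qquad\Omega=\mathbb EY_0Y_0^\top,\qquad H_j=B_j^{-1/2}\Pi_j^{21}A_j^{-1/2},\\ Q_j=B_j^{-1/2}\Pi_j^{22}B_j^{-1/2},\qquad\widehat Q_j=A_j^{-1/2}(I-\Pi_j^{11})A_j^{-1/2}.\end{gathered}\tag{A.6}$$
Their right sides define a continuous map of $\Theta$ into itself. By Brouwer's theorem they have a solution, which we fix.

**Step 3: Realization in $\mathcal H$.** Let the random policy be a function of $\omega=(\gamma_0,\gamma_1)$. Let $\mathcal G$ be the closed linear span of $\gamma_2,\gamma_3,\dots$ and of all the $\ell_sU$. It is a Gaussian space independent of $\omega$. By a *fresh* Gaussian vector we mean a linear function of seeds $\gamma_i$, $i\ge2$, not used elsewhere. Every $\ell_s^*$ vanishes on $\mathcal H_0$, and hence on $Y_0$ and on fresh vectors.

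We divide each step $j$ into substeps $l\in[m]$ and put $h=\delta/m$. Take fresh standard normal vectors $\zeta$ and $\zeta_{jl}$ in $\mathbb R^r$, and let $\bar\zeta$ be the average of the $\zeta_{jl}$. Set
$$e=\ell(Y_0)+\sqrt\lambda\,\zeta,\qquad e_{jl}=he+\sqrt h\,\Sigma^{1/2}(\zeta_{jl}-\bar\zeta).$$
By (A.4), $e$ has covariance $\Sigma$. Hence the $e_{jl}$ are independent $N(0,h\Sigma)$ vectors with sum $e$. Take also fresh vectors $f_{jl}\sim N(0,h\lambda I)$.

We now define variables in lexicographic order of $(j,l)$. For $l=1$, let $\xi_{j1}$ and $\eta_{j1}$ be fresh, with covariances $hS\circ Q_j$ and $hS\circ\widehat Q_j$. For $l\ge2$, let
$$\xi_{jl}=\ell(u_{j,l-1}),\qquad\eta_{jl}=-\tilde\ell(v_{j,l-1}).$$
In both cases put
$$g_{jl}=\frac1{\sqrt h}\binom{A_j^{-1/2}(\xi_{jl}+e_{jl})}{B_j^{-1/2}(\eta_{jl}+f_{jl})},$$
$$u_{jl}=\sqrt h\,B_j^{-1/2}[P_jg_{jl}]_2,\qquad v_{jl}=\sqrt h\,A_j^{-1/2}[(I-P_j)g_{jl}]_1.$$
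Here $P_j=P_j(g_1,\dots,g_{j-1})$ is given by the random policy, and $g_j=m^{-1/2}\sum_lg_{jl}$.

We claim that the $g_{jl}$ are independent standard normal vectors, independent of $\omega$. Suppose this holds for all indices before $(j,l)$. The earlier pairs $(u,v)$ are then martingale differences for the filtration generated by $\omega$ and the $g$'s. They are therefore uncorrelated with $Y_0$ and across indices. By (A.6) and the identities $P^2=P$ and $P(I-P)=0$, at each earlier index $(j',l')$ we have
$$\mathbb Eu_{j'l'}u_{j'l'}^\top=hQ_{j'},\qquad\mathbb Ev_{j'l'}v_{j'l'}^\top=h\widehat Q_{j'},\qquad\mathbb Eu_{j'l'}v_{j'l'}^\top=0.\tag{A.7}$$
By (A.4), the vectors $\xi$ and $\eta$ defined up to and including $(j,l)$ are uncorrelated with one another and with all the $e_{j'l'}$ and $f_{j'l'}$. Moreover, $\xi_{jl}$ and $\eta_{jl}$ have covariances $hS\circ Q_j$ and $hS\circ\widehat Q_j$. So $g_{jl}$ has identity covariance and is uncorrelated with its predecessors. All these vectors have coordinates in $\mathcal G$, which proves the claim. In particular, (A.7) holds at every index.

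We may therefore form the endpoint $(Z,Y)$ in (A.3) with these $g_j$, and (A.5) holds for it. Writing $u_j=\sum_lu_{jl}$ and $v_j=\sum_lv_{jl}$, we have
$$u_j=\sqrt\delta\,B_j^{-1/2}[P_jg_j]_2,\qquad\sqrt\delta\,A_j^{1/2}[P_jg_j]_1=\sum_l(\xi_{jl}+e_{jl})-A_jv_j.$$
Consequently,
$$Y=Y_0+\sum_ju_j,\qquad Z=D_{\rm av}b+\bar\chi Y_0+e+\sum_j\Big(\sum_l\xi_{jl}+\chi_ju_j-A_jv_j\Big).\tag{A.8}$$

**Step 4: The input produced by $Y$.** The vector $(P_j-\Pi_j)g_{jl}$ is centered and is uncorrelated with every $g_{j'l'}$. Each element of $\mathcal G$ is a linear combination of coordinates of the $g_{j'l'}$, plus a variable independent of them and of $\omega$. So $(P_j-\Pi_j)g_{jl}$ is orthogonal to $\mathcal G$. By (A.6), the projection of $u_{jl}$ onto $\mathcal G$ is therefore
$$H_j(\xi_{jl}+e_{jl})+Q_j(\eta_{jl}+f_{jl}).$$
The range of $\ell_s$ lies in $\mathcal G$, so $\ell_s^*$ depends only on this projection. For $s(a)\in[2p]$, equation (1) gives
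$$\ell^*_{\overline{s(a)}}\,\ell(U)_{a'}=R_{aa'}U_{a'},\qquad\ell^*_{\overline{s(a)}}\,\tilde\ell(V)_{a'}=S_{aa'}V_{a'}.$$
With the convention $u_{j0}=v_{j0}=0$, and since $\mathbb Eu_{jl}=0$, we obtain
$$\mathsf Wu_{jl}=\ell(u_{jl})+D_{\rm id}u_{jl}+(R\circ H_j)(u_{j,l-1}+hY_0)-(S\circ Q_j)v_{j,l-1}.$$
Sum over $l$ and use $\ell(u_{jl})=\xi_{j,l+1}$ for $l<m$. The boundary terms involve only $\xi_{j1}$, $u_{jm}$ and $v_{jm}$, so
$$\mathsf Wu_j=\sum_l\xi_{jl}+\chi_ju_j+\delta(R\circ H_j)Y_0-(S\circ Q_j)v_j+O(\sqrt h).$$
The remainder is measured in $L^2$, and its constant does not depend on $m$. Also $\mathsf WY_0=\ell(Y_0)+D_{\rm id}Y_0+D_{\rm av}b$. Adding these identities and subtracting (A.8) yields
$$\mathsf WY-Z=\Sigma\sum_jv_j-\sqrt\lambda\,\zeta+O\big(\sqrt{K/m}\big).\tag{A.9}$$

**Step 5: The trace identity.** Because $\operatorname{tr}\Pi_j=r$, equations (A.6) imply
$$\operatorname{tr}(A_j\widehat Q_j)=r-\operatorname{tr}\Pi_j^{11}=\operatorname{tr}\Pi_j^{22}=\operatorname{tr}(B_jQ_j).$$
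The terms $\operatorname{tr}((S\circ Q_j)\widehat Q_j)$ and $\operatorname{tr}((S\circ\widehat Q_j)Q_j)$ on the two sides are equal. Cancelling them leaves
$$\operatorname{tr}(\Sigma\widehat Q_j)=\lambda\operatorname{tr}Q_j.$$
By (A.7) and the orthogonality of martingale differences,
$$\Big\|\Sigma\sum_jv_j\Big\|^2=\delta\sum_j\operatorname{tr}(\Sigma^2\widehat Q_j)\le\|\Sigma\|\,\lambda\,\delta\sum_j\operatorname{tr}Q_j=\|\Sigma\|\,\lambda\,\|Y-Y_0\|^2.$$
We have $\|\Sigma\|\le\rho^2+1$. Since $Y_0=\mathbb E[Y\mid\omega]$, inequality (A.5) gives $\|Y-Y_0\|\le\|Y\|\le\rho$. For large $m$, (A.9) now gives $\|\mathsf WY-Z\|\le C\sqrt\lambda$, where $C$ depends only on $r$. Together with (A.5), this shows that $\|Y-\psi^\tau(\mathsf WY)\|\le C(r,L)\sqrt\lambda$. Since $\lambda$ is arbitrary, the theorem follows. ∎

### A.3 Proof of Proposition 2

**Lemma A.2.** *Under Assumption 1(i) there is a constant $C_0$ such that the following event $\mathcal E_n$ has probability tending to one. For all $m\in[n]$, all $\mathcal S\subset[n]$ with $|\mathcal S|\le m$, and all $d\in\mathbb R^{n\times k}$ with at most $m$ nonzero rows,*
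$$\sum_{i\in\mathcal S}|(T^\circ d)_i|^2\le C_0(m/n)^{2/3}\|d\|_F^2.$$

Let the grid in Algorithm 2 be an $\varepsilon/(2+2L)$-net of $[-1,1]^k$. The map $\varphi_i(\cdot,z_i)$ has a fixed point in the cube, and a nearest grid point meets the requirement of line 3.

Put $a=4\varepsilon_0^2/\varepsilon^2$, so that $|\mathcal S_0|\le an$. Choose $\varepsilon_0$ so small that $512\,kC_0L^2a^{2/3}<\varepsilon^2$. If the algorithm reaches round $t$, then $m=|\mathcal S_t|\le8^{-t}an$, and the change $d$ made in line 3 has $\|d\|_F^2\le4km$. Suppose the algorithm fails in this round. Then some $\mathcal S\subset\mathcal S_{t+1}$ has $m/8<|\mathcal S|\le m$. On $\mathcal E_n$ this gives
$$\frac m8\cdot\frac{4^{-t-2}\varepsilon^2}{L^2}\le C_0\,4^{-t}a^{2/3}\cdot4km,$$
which contradicts the choice of $\varepsilon_0$. So the algorithm outputs a point.

Fix a unit $i$. Its residual is at most $\varepsilon/2$ immediately after its last replacement, or at the start if it is never replaced. It belongs to no later set $\mathcal S_{t+1}$, so from then on $z_i$ moves by at most $\sum_{t\ge0}2^{-t-2}\varepsilon/L=\varepsilon/(2L)$. Its final residual is at most $\varepsilon$.

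Line 1 costs $O(n^2)$. Round $t$ costs $O(n|\mathcal S_t|)$ operations, including $O(|\mathcal S_t|)$ evaluations, and line 5 ensures that $\sum_t|\mathcal S_t|\le8n/7$. ∎

### A.4 Proof of Theorem 2

Fix $\vartheta\in(0,1)$. The constants $C$ below do not depend on $\vartheta$, on $n$, or on the response maps.

Take a finite $\vartheta$-net of the ball of radius $1/\vartheta$ in $\mathbb R^r$. The *type* of $\varphi\in\mathcal L$ is the table of its values on this net, with each coordinate rounded down to a multiple of $\vartheta$. Only finitely many types occur. Number them $1,\dots,q$ and choose a representative $\varphi^t\in\mathcal L$ of each. Then
$$|\varphi_i(z)-\varphi^{t_i}(z)|\le(2L+\sqrt k)\vartheta\qquad\text{for }|z|\le1/\vartheta.\tag{A.10}$$

Let $\mathcal M$ be a finite $\vartheta$-net, in the $\ell_1$ distance, of the probability vectors on $[q]$. For each $\mu\in\mathcal M$, Theorem 1 and Proposition 1(b) give a program with $k$ output vectors whose limit $X$ satisfies
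$$\|X-\varphi^{f_\mu(\gamma_0)}(\mathsf TX)\|<\vartheta.$$
This specifies Algorithm 1. Classification and reordering cost $O(n)$, the program costs $O(n^2)$, and the repair was counted in Appendix A.3. This proves part (a).

For part (b), note that the reordering depends only on $\gamma_0$ and the types. The matrices and the other seeds are independent of $\gamma_0$, and their joint law is invariant under relabeling the units. Hence the empirical law of the rows of $(\gamma_0,y,Ty)$ has the same distribution as it would have without the reordering.

Append the products $M_sy$ to the program and apply Proposition 1(a), which also shows that the average row of $y$ converges to $\mathbb EX$. The function $(\gamma,y,z)\mapsto|y-\varphi^{f_\mu(\gamma)}(z)|^2$ has quadratic growth and is continuous except at finitely many values of $\gamma$. Therefore, with probability tending to one,
$$\frac1n\sum_{i\in[n]}\big|y_i-\varphi^{f_\mu(\gamma_{0i})}((Ty)_i)\big|^2\le\vartheta^2.\tag{A.11}$$
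By the law of large numbers, with probability tending to one the reordering leaves at most $\vartheta n$ units with $f_\mu(\gamma_{0i})\ne t_i$. Both statements are uniform in the response maps, because $\mathcal M$ is finite.

Suppose these two events and $\mathcal E_n$ occur. Lemma A.2 with $m=n$ gives $\|Td\|_F\le C\|d\|_F$ for all $d$. By (A.11), $\|y\|_F\le(\sqrt k+1)\sqrt n$, so at most $C\vartheta^2n$ rows of $Ty$ have norm above $1/\vartheta$. Apply (A.10) to the remaining correctly matched units, and bound the responses by $\sqrt k$ at all other units. With (A.11), this gives $\|y-\Phi(y)\|_F^2\le C\vartheta n$. The point $x=\Phi(y)$ lies in $[-1,1]^{n\times k}$ and satisfies
$$\|x-\Phi(x)\|_F\le CL\|y-\Phi(y)\|_F\le C\sqrt{\vartheta n}.$$
Choose $\vartheta$ so that the right side is at most $\varepsilon_0\sqrt n$, and apply Proposition 2. ∎

## B Proofs of Lemmas

### B.1 Proof of Lemma A.1

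Here $C$ depends only on $r$ and $\Lambda$. Put $\delta=1/K$ and $\sigma=\delta^{1/6}$. For $w=(z,y)\in\mathbb R^{2r}$ and $g\sim N(0,I_{2r})$, define
$$V_K(w)=|y-\psi(z)|,\qquad V_{j-1}(w)=\min_{P\in\mathbb G}\mathbb EV_j(w+\sqrt\delta\,N_jPg).$$
Each $V_j$ is $(1+\Lambda)$-Lipschitz, and $|V_{j-1}-V_j|\le C\sqrt\delta$. Since $\mathbb G$ is compact, minimizers can be chosen Borel in $w$. The resulting controls, started at $w$, give $\mathbb E|Y-\psi(Z)|=V_0(w)$. The admissible starting points are the zeros of $\pi(z,y)=z-\bar\chi y-c$. We show that
$$V_0(w)\le C\sigma\quad\text{for some }w\text{ with }\pi(w)=0.\tag{B.1}$$

*A differential inequality.* Let $U_j$ be the convolution of $V_j$ with a standard mollifier at scale $\sigma$. Then
$$|U_j-V_j|\le C\sigma,\quad|\nabla U_j|\le C,\quad\|\nabla^3U_j\|\le C\sigma^{-2},\quad\|\nabla^2(U_{j-1}-U_j)\|\le C\sqrt\delta\,\sigma^{-2}.$$
For each fixed $P$, the inequality $V_{j-1}\le\mathbb EV_j(\cdot+\sqrt\delta N_jPg)$ is preserved by convolution. Taylor's formula then gives
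$$U_{j-1}-U_j\le\frac\delta2\operatorname{tr}\big(PN_j^\top\nabla^2U_j\,N_j\big)+C\delta^{3/2}\sigma^{-2}.$$
On the interval $\mathcal I_j=[1-j\delta,\,1-(j-1)\delta]$, let $U(t,\cdot)$ interpolate linearly from $U_j$ to $U_{j-1}$. Thus $U(0,\cdot)=U_K$ and $U(1,\cdot)=U_0$. Since $\sqrt\delta\,\sigma^{-2}=\sigma$, we have inside $\mathcal I_j$
$$\partial_tU\le\tfrac12\operatorname{tr}\big(PN_j^\top\nabla^2U\,N_j\big)+C\sigma\qquad\text{for every }P\in\mathbb G.\tag{B.2}$$

*Transport of the graph.* Let $\psi_\sigma$ be the mollification of $\psi$, and fix $\beta\ge1$. Starting from $w_0(z)=(z,\psi_\sigma(z))$, solve
$$\dot w_t(z)=-\frac\beta2N_jN_j^\top\nabla U(t,w_t(z)),\qquad t\in\mathcal I_j.$$
The vector field is bounded by $C\beta$ and has bounded spatial derivatives. Its flow consists of diffeomorphisms, so the $2r\times r$ Jacobian $Dw_t(z)$ has rank $r$. Write $\operatorname{vol}(E)=\det(E^\top E)^{1/2}$.

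On $\mathcal I_j$, put $E_t=N_j^{-1}Dw_t(z)$, and let $P\in\mathbb G$ be the projection onto its range. Then $\dot E_t=-\frac\beta2N_j^\top\nabla^2U\,N_jE_t$, and hence
$$\frac d{dt}\log\operatorname{vol}(E_t)=-\frac\beta2\operatorname{tr}\big(PN_j^\top\nabla^2U\,N_j\big).$$
Also $\frac d{dt}U(t,w_t)=\partial_tU-\frac\beta2|N_j^\top\nabla U|^2\le\partial_tU$. By (B.2),
$$\frac d{dt}\Big[U(t,w_t(z))+\frac1\beta\log\operatorname{vol}(E_t)\Big]\le C\sigma.$$
The difference between $\log\operatorname{vol}(E_t)$ and $\log\operatorname{vol}(Dw_t)$ is bounded in terms of $N_j$ alone. At time zero, $U(0,w_0(z))\le C\sigma$ and $\operatorname{vol}(Dw_0)\le C$. Summing over the intervals gives, for every $z$,
$$U_0(w_1(z))+\frac1\beta\log\operatorname{vol}(Dw_1(z))\le C\sigma+\frac{C_*}\beta,\tag{B.3}$$
where $C_*$ may depend on $N_1,\dots,N_K$ but not on $\beta$ or $z$.

*A point where the volume is not too small.* The smooth map $F=\pi\circ w_1:\mathbb R^r\to\mathbb R^r$ satisfies $|F(z)-z|\le C\beta$. By Brouwer's theorem it is surjective. The preimage of the ball of radius $\sigma$ about the origin lies in the ball of radius $C\beta$. By the area formula, there is a point $z$ with
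$$|F(z)|\le\sigma,\qquad|\det DF(z)|\ge\big(\sigma/(C\beta)\big)^r.$$
Since $|\det DF|\le C\operatorname{vol}(Dw_1)$, inequality (B.3) gives
$$U_0(w_1(z))\le C\sigma+\frac{C_*+r\log(C\beta/\sigma)}\beta.$$
Take $\beta$ so large that the last term is at most $\sigma$. Subtracting $F(z)$ from the first half of $w_1(z)$ produces a zero of $\pi$ and changes $U_0$ by at most $C\sigma$. This proves (B.1).

*Second moment.* We have found a policy for which $\Delta=|Y-\psi(Z)|$ satisfies $\mathbb E\Delta\le CK^{-1/6}$. In particular, $|y_0|=|\mathbb EY|\le C$. Burkholder's inequality gives $\mathbb E|Y-y_0|^4\le C$, so $\mathbb E\Delta^4\le C$. By Hölder's inequality,
$$\mathbb E\Delta^2\le(\mathbb E\Delta)^{2/3}(\mathbb E\Delta^4)^{1/3}\le CK^{-1/9},$$
which is below $\lambda$ for large $K$. ∎

### B.2 Proof of Lemma A.2

An $m\times m$ matrix with independent centered sub-Gaussian entries has norm at most $C(2\sqrt m+t)$ with probability at least $1-2e^{-t^2}$, where $C$ depends only on the sub-Gaussian norm (Vershynin, 2018, Theorem 4.4.5). Apply this with $t^2=4m\log(en/m)$ to each $m\times m$ submatrix of each $\sqrt n\,G_s$. There are at most $p(en/m)^{2m}$ such submatrices. The total failure probability is at most
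$$2p\sum_{m\in[n]}(en/m)^{-2m},$$
which tends to zero by dominated convergence.

Outside this event, every $m\times m$ submatrix of every $M_s$, $s\in[2p]$, has squared norm at most
$$C(m/n)\log(en/m)\le2C(m/n)^{2/3}.$$
An $m\times m$ submatrix of $M_{\rm av}$ has norm $m/n$. Summing over the $2p+1$ blocks of $T^\circ$ proves the lemma. ∎
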